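# Non-Ising behaviour at the tricritical point of the Blume-Capel model on $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a tricritical point of the Blume-Capel model on $\mathbb Z^2$ is never in the Ising universality class: whatever the normalisation, its spin correlations do not converge to those of the critical Ising model. More generally, a Möbius covariant scaling limit at a tricritical point, with spin dimension below $1/4$, must have two thermal scaling dimensions that are at most $2$. The proof constructs a renormalisation group around the critical Blume-Capel measure itself, and requires neither integrability nor a weak coupling. Its main input is that the magnetisation field carries all long-range correlations. We derive this from disagreement percolation, crossing estimates and stochastic localisation.

## 1 Introduction

Fix a finite set $\Lambda\subset\mathbb Z^2$, an inverse temperature $\beta>0$, a crystal field $\Delta\in\mathbb R$ and a boundary condition $\xi\in\{-1,0,1\}^{\mathbb Z^2}$. The Blume-Capel measure $\mu^\xi_{\Lambda,\beta,\Delta}$ gives each configuration $\sigma$ that agrees with $\xi$ outside $\Lambda$ a probability proportional to
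$$\exp\Big(\beta\sum_{xy\cap\Lambda\neq\emptyset}\sigma_x\sigma_y+\Delta\sum_{x\in\Lambda}\sigma_x^2\Big),$$
where the first sum is over nearest-neighbour edges. The constant boundary conditions are written $+,0,-$, and we omit $\Lambda$ for infinite-volume limits. The critical point is $\beta_c(\Delta)=\inf\{\beta:\mu^+_{\beta,\Delta}[\sigma_0]>0\}$. The transition at $\Delta$ is *continuous* if $\mu^+_{\beta_c(\Delta),\Delta}[\sigma_0]=0$, and *discontinuous* otherwise.

The model goes back to Blume [Bl] and Capel [Ca], and is the standard example of a system whose transition changes order. Gunaratnam, Krachun and Panagiotis [GKP] proved that $\beta_c$ is continuous and non-increasing. They also proved that the set $\mathcal D$ of $\Delta$ with a discontinuous transition is open, non-empty and disjoint from $[-\log4,\infty)$. A *tricritical point* is a boundary point of $\mathcal D$. Thus tricritical points exist, and the transition at each of them is continuous.

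The interest of such a point lies in the prediction that it carries a new universality class. In the interior of the continuous regime one expects the Ising limit, with central charge $1/2$ and spin dimension $1/8$. This limit has a single relevant thermal operator, of dimension $1$. At the tricritical point one expects central charge $7/10$, spin dimension $3/40$, and two relevant thermal operators, of dimensions $1/5$ and $6/5$; see [FQS], and [Be] for numerics. Tricritical behaviour has been established for Kac interactions [SW] and for weakly coupled models in three dimensions [BLS]. For the nearest-neighbour planar model, however, the estimates of [GKP] take the same form at all continuous transitions. To our knowledge, no earlier result separates a tricritical point from an Ising one.

In this article we prove such a result. We identify $\mathbb R^2$ with $\mathbb C$ and take integer parts coordinatewise.

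**Definition 1.1.** Suppose that the transition at $\Delta$ is continuous, and let $\mu=\mu^+_{\beta_c(\Delta),\Delta}$. The model has the *conformal limit* $S$ at $\Delta$ if there are numbers $\varrho(n)>0$ such that
$$\varrho(n)^{-k}\mu[\sigma_{\lfloor nz_1\rfloor}\cdots\sigma_{\lfloor nz_k\rfloor}]\longrightarrow S(z_1,\dots,z_k)$$
for all $k$ and all distinct $z_1,\dots,z_k\in\mathbb C$, and the following hold. The function $S$ is continuous, $S(z,w)=|z-w|^{-2X_\sigma}$ for some $X_\sigma\in(0,1/4)$, and $S(z_1,\dots,z_k)=S(\phi(z_1),\dots,\phi(z_k))\prod_i|\phi'(z_i)|^{X_\sigma}$ for every Möbius map $\phi$.

The critical Ising model has such a limit [CHI], with $X_\sigma=1/8$ and
$$S_{\rm Ising}(z_1,\dots,z_k)^2=2^{-k/2}\sum_{\substack{\epsilon\in\{\pm1\}^k\\ \sum_i\epsilon_i=0}}\ \prod_{i<j}|z_i-z_j|^{\epsilon_i\epsilon_j/2}.\tag{1.1}$$
Our first theorem is unconditional.

**Theorem 1.2.** *Let $\Delta$ be a tricritical point. There is no normalisation $\varrho$ for which the spin correlations at $(\beta_c(\Delta),\Delta)$ converge to $S_{\rm Ising}$.*

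To state the second theorem, we recall how scaling dimensions are read off from $S$. Let $z,w$ be sets of an even number of points in the punctured unit disc, and put
$$\langle z,w\rangle=S(z,1/\bar w)\prod_j|w_j|^{-2X_\sigma}.\tag{1.2}$$
This form is positive semidefinite and defines a real Hilbert space $\mathcal H$. The dilations $[z]\mapsto\lambda^{X_\sigma\#z}[\lambda z]$, $0<\lambda\le1$, act on $\mathcal H$ as $\lambda^D$ for a self-adjoint operator $D\ge0$; see Lemma 3.2. Restrict $D$ to the vectors that are invariant under the eight symmetries of the square and orthogonal to $[\emptyset]$. The *thermal dimensions* $X_1\le X_2$ are the first two min-max values of this restriction. If its spectrum is discrete, they are its two lowest eigenvalues, counted with multiplicity.

**Theorem 1.3.** *Suppose that the model has a conformal limit at $\Delta_0$ with $X_2>2$. Then the transition is continuous for all $\Delta$ in a neighbourhood of $\Delta_0$. In particular, every conformal limit at a tricritical point satisfies $X_1\le X_2\le2$.*

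Theorem 1.2 follows, because $S_{\rm Ising}$ has $X_1=1$ and $X_2\ge3$ (Proposition 3.3).

Theorem 1.3 is a stability statement. Stability of the Ising limit is known for Hamiltonians close to the solvable one: see Giuliani, Greenblatt and Mastropietro [GGM] for energy correlations, and the recent preprint [OAI] for spin correlations. No solvable Hamiltonian is available near a tricritical point, so we perturb around the unknown measure $\mu$ itself. We use a polymer renormalisation in the manner of Brydges and Yau [BY], with conditional expectations under $\mu$ in place of Gaussian integration. The unstable direction is tuned as in Bleher and Sinai [BS].

The crux is to control the linearised flow. The hypothesis concerns only spins at macroscopic distances from each other, whereas the flow generates arbitrary local functions. Some of these could have slowly decaying correlations that $S$ does not detect. We exclude this by showing that a noisy observation of the magnetisation in an annulus screens the inside from the outside. The argument plays two estimates against each other. Stochastic localisation [El, EM] bounds the total information that the observation gathers about the boundary condition. A disagreement path across the annulus, on the other hand, would supply a fixed amount of information at every scale.

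The disagreement percolation that we use is that of Sheffield [Sh] and Aizenman, Harel and Peled [AHP]; see [EHL] for a recent treatment for general spin models. For the Ising model, it has been combined with noisy observations of the spins in [PM].

**Remark 1.4.** We do not prove that the tricritical point is unique, or that a scaling limit exists there. Theorem 1.2 depends on neither statement. The restriction $X_\sigma<1/4$ enters only through Lemma 3.1, and it covers both predicted values.

We end with a question that our method leaves open.

**Question.** Can $S_{\rm Ising}$ arise at a tricritical point as a limit along a subsequence of scales?

### 1.1 Paper organisation

Section 2 collects the percolation tools. In Section 3 we construct the magnetisation field and bound the thermal dimensions of $S_{\rm Ising}$. In Section 4 we prove the screening property and deduce estimates on the linearised flow. Section 5 defines the renormalisation map, and Section 6 proves the two theorems.

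## 2 Percolation representations

Write $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$ and $\Lambda_n(z)=z+\Lambda_n$. Let $\mathcal F(A)$ be the set of bounded real functions of the spins in $A$. We write $\|f\|$ for the supremum norm, $\operatorname{osc}f$ for the diameter of the range of $f$, and $\tau_u$ for translation by $u$. A function is *even* if it is invariant under $\sigma\mapsto-\sigma$, and *symmetric* if it is invariant under the symmetries of the square. Constants $c,C>0$ may change from line to line. We freely use the FKG inequality for the spins, which holds with arbitrary single-site weights.

### 2.1 The dilute random cluster model

The dilute random cluster measure $\varphi$ of Graham and Grimmett [GG] lives on pairs $(\psi,\omega)$. Here $\psi$ is a site configuration and $\omega$ is a set of edges between occupied sites. The weight of a pair is
$$e^{\Delta\sum\psi_x-\beta\sum\psi_x\psi_y}(e^{2\beta}-1)^{\sum\omega_e}\,2^{\#\text{clusters}}.$$
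Spins are obtained by setting $\sigma^2=\psi$ and giving independent uniform signs to the clusters. Given $\sigma$, the edges with $\sigma_x\sigma_y=1$ are open independently with probability $p=1-e^{-2\beta}$. The measure is positively associated and monotone in the boundary condition. The extremal measures $\varphi^0,\varphi^1$ correspond to $\mu^0,\mu^+$. The proofs of these facts in [GG, GKP] apply to any finite graph.

**Theorem 2.1** ([GKP, Section 6 and Theorem 8.5]). *For every $(\beta,\Delta)$ one of the following holds.*

- **(SubCrit)** *For all $n$, $\varphi^1_{\Lambda_n}[0\leftrightarrow\partial\Lambda_n]\le e^{-cn}$.*
- **(SupCrit)** *For all $n$, $\varphi^0_{\Lambda_{2n}}[\Lambda_n\text{ is crossed horizontally}]\ge1-e^{-cn}$.*
- **(DiscontCrit)** *The infinite-volume measures $\varphi^0$ and $\varphi^1$ differ.*
- **(ContCrit)** *For every $\rho>0$, the probability that $[0,\rho n]\times[0,n]$ is crossed horizontally stays bounded away from $0$ and $1$, uniformly in large $n$ and in the boundary condition at distance $n$.*

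*Moreover, (ContCrit) holds if and only if $\beta=\beta_c(\Delta)$ and the transition at $\Delta$ is continuous.*

Under (ContCrit), gluing crossings shows that $\Lambda_{2n}\setminus\Lambda_n$ is crossed from inside to outside with probability in $[c,1-c]$, under wired boundary conditions on both sides. It also shows that a site is connected to distance $n$ with probability at most $Cn^{-c}$.

### 2.2 Two criteria based on partition functions

Let $Z^+_L$ be the partition function on the torus of side $L$. Let $Z^-_L$ be the one in which the spins are antiperiodic in the horizontal direction, and set $R_L=Z_L^-/Z_L^+$.

**Lemma 2.2.** *Under (SubCrit), $R_L\to1$, and under (SupCrit), $R_L\to0$. Under (ContCrit), for $L$ large,*
$$c\le R_L\le1-c\qquad\text{and}\qquad|\nabla_{\beta,\Delta}\log R_L|\ge cL^c.$$

*Proof.* Let $\varphi$ be the measure on the torus, and let $E$ be the event that no open cycle has odd horizontal winding number. Antiperiodic signs can be assigned to the clusters exactly when $E$ occurs. Hence $R_L=\varphi[E]$.

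Under (SubCrit), all clusters have diameter less than $L/4$ with high probability, so $R_L\to1$. Now assume (SupCrit) and let $n=\lfloor L/10\rfloor$. On $E$ there is a non-contractible dual cycle. It contains a path whose bounding box has longer side $2n-1$. Closing two more edges, at bounded cost, produces a dual crossing of a translate of $\Lambda_n$. Thus $R_L\le CL^4e^{-cn}$. Under (ContCrit), gluing produces a horizontal open cycle with probability at least $c$, and likewise a vertical dual cycle.

For the gradient, set $\delta(X)=\varphi[X]-\varphi[X\mid E]$, which is non-negative for increasing $X$. Differentiating the weights gives
$$-\partial_\Delta\log R_L=\sum_x\delta(\psi_x),\qquad-\partial_\beta\log R_L=\frac2p\sum_e\delta(\omega_e)-\sum_{xy}\delta(\psi_x\psi_y).$$
Since $\psi_x+\psi_y-\psi_x\psi_y$ is increasing, $\delta(\psi_x\psi_y)\le\delta(\psi_x)+\delta(\psi_y)$. Therefore
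$$\sum_x\operatorname{Cov}(\mathbf 1_{E^c},\psi_x)+\sum_e\operatorname{Cov}(\mathbf 1_{E^c},\omega_e)\le C|\nabla\log R_L|.$$

We apply the OSSS inequality of [GKP, Theorem 8.1 and Proposition 8.3], which extends [DRT] and whose proof is valid on any finite graph. It bounds $\operatorname{Var}(\mathbf 1_{E^c})$ by the sum of these covariances weighted by revealments, for any decision tree that queries an edge only after its endpoints. Exploring the clusters that meet a uniformly chosen column determines $E$, with revealments at most $CL^{-c}$. The bound follows. ∎

Let $\Pi(\beta,\Delta)=\lim_LL^{-2}\log Z_L^+$ be the pressure, which is convex.

**Lemma 2.3.** *If both partial derivatives of $\Pi$ exist at $(\beta,\Delta)$, then $\varphi^0=\varphi^1$.*

*Proof.* The Gibbs measures $\mu^0$ and $\mu^+$ are invariant under the lattice symmetries, so each gives a subgradient of $\Pi$. They therefore agree on $\sigma_x^2$ and on $\sigma_x\sigma_y$ for neighbours $x,y$. Since $\varphi^0\preceq\varphi^1$ have the same site densities, $\psi$ has the same law under both. The identity $\varphi[\omega_{xy}]=\frac p2(\mu[\sigma_x\sigma_y]+\varphi[\psi_x\psi_y])$ shows that the edge densities agree as well. Ordered measures with equal densities coincide. ∎

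### 2.3 Mixing

From now on we fix $\Delta_0$ with a continuous transition. Unless stated otherwise, all measures have parameters $q_0=(\beta_c(\Delta_0),\Delta_0)$. By FKG the Gibbs measure $\mu$ is unique.

**Lemma 2.4.** *For all $n\geq1$, all $\xi$ and all non-negative $f\in\mathcal F(\Lambda_n)$,*
$$c\,\mu[f]\le\mu^\xi_{\Lambda_{2n}}[f]\le C\mu[f].$$
*Consequently, $|\operatorname{Cov}(f,g)|\le C(n/m)^c\|f\|\|g\|$ for $f\in\mathcal F(\Lambda_n)$ and $g\in\mathcal F(\Lambda_m^c)$.*

*Proof.* Let $Z(\eta,\xi)$ be the partition function of $\Lambda_{2n}\setminus\Lambda_n$ with $\eta$ inside and $\xi$ outside. By FKG, the ratio
$$\Gamma(\eta,\xi)=\frac{Z(\eta,\xi)Z(-,-)}{Z(\eta,-)Z(-,\xi)}$$
is increasing in each variable, so $1\le\Gamma\le\Gamma(+,+)$. The random cluster representation gives
$$\Gamma(+,+)^{-1}=\varphi^1[\text{the annulus is not crossed}]^2\in[c,1-c].\tag{2.1}$$
The density of $\mu^\xi_{\Lambda_{2n}}$ with respect to $\mu^-_{\Lambda_{2n}}$ on $\mathcal F(\Lambda_n)$ is proportional to $\Gamma(\cdot,\xi)$. This proves the first claim. It implies that taking the conditional expectation across a dyadic annulus contracts oscillations by a factor $1-c$, which gives the second. ∎

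### 2.4 Disagreement percolation

Let $\nu^\xi$ be the Blume-Capel measure on a finite set $\Lambda$, modified by arbitrary positive single-site weights. Under $\mathbf P^{\xi,\xi'}_\Lambda$, sample $\sigma\sim\nu^\xi$ and $\sigma'\sim\nu^{\xi'}$ independently and put $\zeta=\sigma-\sigma'$. Then open each edge $xy$ meeting $\Lambda$ independently with probability $1-e^{-\beta(\zeta_x\zeta_y)_+}$. Let $\omega^+$ be the set of open edges on which $\zeta>0$, and let $\mathcal C$ be the set of sites connected to $\Lambda^c$ by $\omega^+$.

**Lemma 2.5.** *The process $\omega^+$ is positively associated, and it is stochastically increasing in $(\xi,-\xi')$. If $\xi\ge\xi'$, then for $x\in\Lambda$, $A\subset\Lambda$ and $f\in\mathcal F(A)$,*
$$\mathbf P^{\xi,\xi'}_\Lambda[x\in\mathcal C]\le\nu^\xi[\sigma_x]-\nu^{\xi'}[\sigma_x]\le2\,\mathbf P^{\xi,\xi'}_\Lambda[x\in\mathcal C],\tag{2.2}$$
$$|\nu^\xi[f]-\nu^{\xi'}[f]|\le2\|f\|\,\mathbf P^{\xi,\xi'}_\Lambda[\mathcal C\cap A\ne\emptyset].\tag{2.3}$$

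*Proof.* The configuration $\omega^+$ is an increasing function of $(\sigma,-\sigma')$ and of independent uniform variables. This gives the first two claims.

With $s=\sigma+\sigma'$ we have $\sigma_x\sigma_y+\sigma'_x\sigma'_y=\frac12(s_xs_y+\zeta_x\zeta_y)$. Given $s$ and $|\zeta|$, the signs of $\zeta$ therefore form a zero-field Ising model with couplings $\frac\beta2|\zeta_x\zeta_y|$. The open edges are its Edwards-Sokal edges. Hence the clusters not attached to the boundary carry independent uniform signs, and flipping such a sign exchanges $\sigma$ and $\sigma'$ on the cluster. If $\xi\geq\xi'$, the clusters attached to the boundary make up $\mathcal C$, where $\zeta\in\{1,2\}$. This yields (2.2). Exchanging the two configurations on $\Lambda\setminus\mathcal C$ yields (2.3). ∎

Let $\mathbf P$ denote the same construction under $\mu\otimes\mu$, and set $\pi(n)=\mu^+_{\Lambda_n}[\sigma_0]$. By (2.2), without extra weights,
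$$\pi(n)\le\mathbf P^{+,-}_{\Lambda_n}[0\in\mathcal C]\le2\pi(n).\tag{2.4}$$

**Proposition 2.6.** *Under $\mathbf P$, the configuration $\omega^+$ contains a circuit in $\Lambda_{2n}\setminus\Lambda_n$ around the origin with probability at least $c$. It connects $0$ to distance $n$ with probability at least $c\pi(2n)$. Moreover, for $n$ large,*
$$c\,\pi(6n)^2\le\mu[\sigma_0\sigma_{(n,0)}]\le\pi(\lfloor n/3\rfloor)^2.\tag{2.5}$$

*Proof.* Consider $\Lambda_{20n}\setminus\Lambda_{10n}$ with $(\sigma,\sigma')=(+,-)$ on both boundaries. When $\omega^+$ does not cross it, we may flip the clusters attached to the inner boundary. This shows that the probability of no crossing is $\Gamma(+,+)^{-1}$, which is at most $1-c$ by (2.1).

A crossing connects $\Lambda_n(z)$ to $\partial\Lambda_{2n}(z)$ for one of boundedly many points $z$ in the middle of the annulus. Apply Lemma 2.4 to both configurations. It follows that, under $\mathbf P$, an $n\times4n$ rectangle is crossed in the short direction with probability at least $c$.

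Köhler-Schindler and Tassion [KT, Theorem 1] proved the following for every positively associated bond percolation that is invariant under the symmetries of $\mathbb Z^2$. The probability of crossing a rectangle in the long direction is at least $\Psi$ of the probability of crossing it in the short direction, where $\Psi$ is a homeomorphism of $[0,1]$ depending only on the aspect ratio. Gluing four long crossings gives the circuit.

The second claim follows from (2.4) and Lemma 2.4. Next, the cluster signs give $2\mu[\sigma_x\sigma_y]=\mathbf E[\zeta_x\zeta_y]\ge\mathbf P[x\leftrightarrow y\text{ in }\omega^+]$. Joining two arms of length $3n$ by a circuit proves the lower bound in (2.5). For the upper bound, condition on the spins outside two non-adjacent boxes. ∎

## 3 Basic facts about the scaling limit

We assume from now on that the model has a conformal limit $S$ at $\Delta_0$, and we fix $\gamma\in(2X_\sigma,1/2)$.

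### 3.1 The magnetisation field

The sequence $\mu[\sigma_0\sigma_{(n,0)}]\sim\varrho(n)^2$ is regularly varying with index $-2X_\sigma$. Potter's bounds [BGT, Theorems 1.5.6 and 1.9.5] and (2.5) give
$$c\varrho(n)\le\pi(n)\le C\varrho(n),\qquad\pi(r)^2\le C\pi(n)^2(n/r)^\gamma\quad(1\le r\le n).\tag{3.1}$$
The next estimate is of the type used for the Ising model in [CGN, CSZ].

**Lemma 3.1.** *Let $\nu$ be $\mu$ or $\mu^\xi_{\Lambda_n}$. Then, for all $k\geq1$,*
$$\sum_{x_1,\dots,x_k\in\Lambda_n}\nu[\sigma_{x_1}\cdots\sigma_{x_k}]^2\le\big(Ck^\gamma n^2\pi(n)^2\big)^k.$$
*Moreover, the convergence in Definition 1.1 holds in $L^2_{\rm loc}(\mathbb C^k)$.*

*Proof.* Let $d_i$ be one plus the distance from $x_i$ to the other points and to $\Lambda_n^c$. Condition on the spins outside the boxes $\Lambda_{\lfloor d_i/4\rfloor}(x_i)$ with $d_i\ge8$. By (3.1),
$$\nu[\sigma_{x_1}\cdots\sigma_{x_k}]^2\le\prod_iC\pi(n)^2(n/d_i)^\gamma.\tag{3.2}$$
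Take the $x_i$ independent and uniform. Write $d_i=\min(d_i^<,d_i^>,d_i^\partial)$, according to earlier points, later points and the boundary. Given the earlier points, $d_i^<\le un$ has probability at most $Cku^2$. Since $4\gamma<2$, it follows that $\mathbb E\prod_i(1\vee n/d_i^<)^{4\gamma}\le(Ck^{2\gamma})^k$, and the same holds for $d_i^>$. Since $2\gamma<1$, we also have $\mathbb E\prod_i(1\vee n/d^\partial_i)^{2\gamma}\le C^k$. Hölder's inequality with exponents $4,4,2$ gives the bound. The last claim follows from (3.2) by dominated convergence. ∎

If $\sigma,\sigma'$ are independent samples from two such measures, then expanding the exponential and using Cauchy-Schwarz gives
$$\mathbb E\exp\Big(\frac{u}{n^2\pi(n)^2}\sum_{x\in\Lambda_n}\sigma_x\sigma'_x\Big)\longrightarrow1\quad\text{as }u\to0,\text{ uniformly in }n.\tag{3.3}$$

For bounded compactly supported $h$, let $\Phi_n(h)=\varrho(n)^{-1}\int\sigma_{\lfloor nz\rfloor}h(z)\,dz$. By Lemma 3.1 the moments of these variables converge, and the $k$th one is at most $(C_hk^{\gamma/2})^k$ in absolute value. Hence $\Phi_n$ converges in finite-dimensional laws to a field $\Phi$ with correlation functions $S$ and finite exponential moments. The law of $\Phi$ is Möbius covariant, and it inherits the lattice symmetries and reflection positivity of $\mu$.

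An *observable* is a bounded Lipschitz function $F$ of finitely many variables $\Phi(\mathbf 1_Q)$, where the $Q$ are squares. Its *support* is the union of these squares, and $F(\Phi_n)$ is its lattice version. We write $\mathscr D_\lambda F$ for $F$ evaluated at $\lambda^{X_\sigma}\Phi(\lambda\,\cdot)$. Moving the sides of a square by $o(1)$ changes $\Phi_n(\mathbf 1_Q)$ by $o(1)$ in $L^2$. Consequently, lattice symmetries act on $F(\Phi_n)$ as they do on $F$, and $F(\Phi_{\lfloor\lambda n\rfloor})=(\mathscr D_\lambda F)(\Phi_n)$, both up to $o(1)$ in $L^2$.

### 3.2 Radial quantisation

**Lemma 3.2.** *The space $\mathcal H$ and the operator $D$ are well defined, and $X_1>0$. Let $F,G$ be even square-integrable functions of $\Phi$, compactly supported in $\{0<|z|<r_1\}$ and $\{|z|>r_2\}$, where $r_1<r_2$. If $F$ is symmetric, then*
$$|\operatorname{Cov}(F,G)|\le(r_1/r_2)^{X_1}\|F\|_2\|G\|_2.\tag{3.4}$$
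*If $X_1<X_2$, there are non-zero linear functionals $\alpha,\alpha^*$, independent of $r_1,r_2$, such that*
$$|\operatorname{Cov}(F,G)-\alpha(F)\alpha^*(G)|\le(r_1/r_2)^{X_2}\|F\|_2\|G\|_2.\tag{3.5}$$
*They satisfy $|\alpha(F)|\le r_1^{X_1}\|F\|_2$, $|\alpha^*(G)|\le r_2^{-X_1}\|G\|_2$ and $\alpha^*(\mathscr D_\lambda G)=\lambda^{-X_1}\alpha^*(G)$.*

*Proof.* This is the construction of Osterwalder and Schrader [OS]. Let $\vartheta$ be the action of $z\mapsto1/\bar z$ on functions of $\Phi$. It is Möbius conjugate to the reflection in a line. Hence $\mathbb E[F\,\vartheta F]\ge0$ for $F$ supported in the punctured disc, and (1.2) is positive semidefinite by continuity.

An even polynomial $F$ in $\Phi$ defines a vector $[F]\in\mathcal H$ by integrating the vectors $[z]$; the integral converges by (3.2). We have $\langle[F],[F']\rangle=\mathbb E[F\,\vartheta F']$. Polynomials are dense, so $F\mapsto[F]$ extends to a contraction from the even functions in $L^2$, with dense range.

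The maps $[F]\mapsto[\mathscr D_\lambda F]$ form a symmetric semigroup, and $\|[\mathscr D_\lambda F]\|\le\|F\|_2$ for all $\lambda\le1$. Iterating the Cauchy-Schwarz inequality shows that they are contractions. They are strongly continuous, so they equal $\lambda^D$ with $D\ge0$. By Lemma 2.4, $\operatorname{Cov}(\mathscr D_\lambda F,\vartheta F)\le C\lambda^c\|F\|^2$ for observables $F$. Thus $D\ge c$ on the orthogonal complement of $[\emptyset]$.

Finally, write $F=\mathscr D_{r_1}F_0$ and $G=\mathscr D_{r_2}\vartheta G_0$. Then $\mathbb E[FG]=\langle(r_1/r_2)^D[F_0],[G_0]\rangle$, and the spectral theorem gives (3.4). If $X_1<X_2$, then $X_1$ is a simple eigenvalue in the symmetric sector. Let $e$ be a unit eigenvector, and set $\alpha(F)=r_1^{X_1}\langle[F_0],e\rangle$ and $\alpha^*(G)=r_2^{-X_1}\langle[G_0],e\rangle$. ∎

### 3.3 The thermal dimensions of the Ising limit

**Proposition 3.3.** *If $S=S_{\rm Ising}$, then $X_1=1$ and $X_2\ge3$.*

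*Proof.* For signs $\epsilon$ on a set $z$, put
$$Q=\sum_i\epsilon_i,\qquad m(z,\epsilon)=\sum_i\epsilon_iz_i,\qquad A(z,\epsilon)=2^{-\#z/2}\prod_{i<j}|z_i-z_j|^{\epsilon_i\epsilon_j/2}.$$
Substituting (1.1) into (1.2) gives
$$\langle z,\lambda^Dw\rangle^2=\sum_{Q(\epsilon)=Q(\epsilon')}\lambda^{Q^2/4}A(z,\epsilon)A(w,\epsilon')\prod_{i,j}|1-\lambda z_i\bar w_j|^{-\epsilon_i\epsilon'_j/2}.$$
The last product is $\exp\big(\frac\lambda2\operatorname{Re}(m(z,\epsilon)\overline{m(w,\epsilon')})+O(\lambda^2)\big)$. In the terms with $Q=0$, the symmetry $\epsilon\mapsto-\epsilon$ replaces the exponential by a hyperbolic cosine. The terms with $|Q|\ge4$ are $O(\lambda^4)$. Define functions of $z$ by
$$g^2=\sum_{Q=0}A,\qquad a=\frac1{g^2}\sum_{Q=2}A,\qquad h=\frac1{\sqrt{32}\,g^2}\sum_{Q=0}A\,|m|^2.$$
Expanding and taking the square root, we obtain
$$\langle z,\lambda^Dw\rangle=g(z)g(w)\Big[1+\lambda a(z)a(w)+\lambda^2\big(h(z)h(w)-\tfrac12a(z)^2a(w)^2+s(z,w)\big)+O(\lambda^3)\Big].$$
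Here $s$ is a sum of terms with angular momentum $\pm1$ or $\pm2$ in $z$. It vanishes when averaged over rotations by multiples of $\pi/2$, while $g,a,h$ are invariant under rotations and reflections.

Let $v$ be a finite linear combination of the vectors $[z]$, averaged over these four rotations. The function $\langle v,\lambda^Dv\rangle$ is the Laplace transform of the spectral measure of $v$. By the expansion, this measure has no mass in $[0,3)$ apart from atoms at $0,1,2$. The atoms at $0$ and $1$ are given by kernels of rank one.

The atom at $2$ is given by the kernel $g(z)g(w)\big(h(z)h(w)-\frac12a(z)^2a(w)^2\big)$, which must therefore be positive semidefinite. For a pair $z$ of points at distance $d$ we have $a=d/2$ and $h=d^2/\sqrt{32}=a^2/\sqrt2$. So the kernel vanishes at $(z,z)$, and hence at $(z,w)$ for every $w$. This forces $h=a^2/\sqrt2$ identically, and there is no atom at $2$. Since the vectors $v$ are dense among the vectors invariant under the four rotations, the result follows. ∎

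## 4 From the scaling limit to local functions

Let $K>1000$ be odd and $\ell_k=K^k$. Let $\mathcal E_k$ be the space of even symmetric functions in $\mathcal F(\Lambda_{16\ell_k})$. We write $T_kf$ for the conditional expectation of $f$ given the spins outside $\Lambda_{\lfloor\ell_{k+1}/2\rfloor}$. The aim of this section is the following proposition.

**Proposition 4.1.** *There is $C_0\ge1$, independent of $K$, such that the following hold for all $k\ge k_0(K)$ and all $f\in\mathcal E_k$ with $\|f\|\le1$.*

*(i) We have $\operatorname{osc}T_kf\le C_0K^{-\min(X_1,2)}$.*

*(ii) Suppose that $X_1<2<X_2$, and let $X'=\min(X_2,3)$. There are functionals $b_k=\operatorname{Cov}(\cdot,g_k)$, with $g_k\in\mathcal F(\Lambda_{3\ell_k}^c)$ independent of $f$, such that*
$$|b_k(f)|\le C_0,\qquad\operatorname{osc}T_kf\le C_0\big(K^{-X_1}|b_k(f)|+K^{-X'}\big),$$
$$|b_{k+1}(\tau_uf)-K^{-X_1}b_k(f)|\le K^{-3}\qquad\text{for all }u\in\ell_k\mathbb Z^2\cap\Lambda_{2\ell_{k+1}}.$$

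We deduce it from the next lemma. It says that, seen from a distance, every bounded function of the spins acts like a function of the magnetisation.

**Lemma 4.2.** *Let $\eta>0$. Let $f_n\in\mathcal F(\Lambda_{2n})$ and $g_n\in\mathcal F(\Lambda_{18n}^c)$ be bounded by $1$ and defined along a sequence $n\to\infty$. There are observables $F,G$ bounded by $1$, supported in $[-3,3]^2\setminus(-2,2)^2$ and $[-9,9]^2\setminus(-6,6)^2$ respectively, such that along a subsequence*
$$|\mu[(f_n-F(\Phi_n))\,g']|\le\eta,\qquad|\mu[f'\,(g_n-G(\Phi_n))]|\le\eta$$
*for all $f'\in\mathcal F(\Lambda_{2n})$ and $g'\in\mathcal F(\Lambda_{18n}^c)$ bounded by $1$. If the $f_n$ are even or symmetric, then so is $F$, and similarly for $G$.*

*Proof of Proposition 4.1 assuming Lemma 4.2.* It suffices to prove the bounds, with room to spare, along a subsequence of an arbitrary sequence $f_k\in\mathcal E_k$ with $\|f_k\|\le1$. We measure lengths in units of $\ell_k$. Lemma 4.2 with $n=8\ell_k$ replaces $f_k$ by an even symmetric observable $F$ supported in $\{0<|z|<34\}$.

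Let $n'=\lfloor K\ell_k/80\rfloor$, and let $u_k$ be the conditional expectation of $f_k-\mu[f_k]$ given the spins outside $\Lambda_{18n'}$. By Lemma 2.4,
$$\operatorname{osc}T_kf_k\le C\mu[|u_k|]=C\operatorname{Cov}(f_k,\operatorname{sign}u_k).$$
Lemma 4.2 at scale $n'$ replaces $\operatorname{sign}u_k$ by an even observable $G$ supported in $\{|z|>K/14\}$. Hence
$$\operatorname{osc}T_kf_k\le C|\operatorname{Cov}(F,G)|+C\eta+o(1).\tag{4.1}$$
Together with (3.4), this proves (i).

For (ii), fix an even observable $G_*$ supported in $\{|z|>2\}$ with $\alpha^*(G_*)=1$; one exists by density. For a large integer $R$, set $g_k=R^{X_1}G_*(\Phi_{R\ell_k})$. By (3.5),
$$b_k(f_k)=\alpha(F)+O(R^{X_1-X'})+O(R^{X_1}\eta)+o(1).$$
Translating $f_k$ by $u$ amounts to translating $G_*$ by at most $3/R$. As $R\to\infty$, this changes $G_*$ by a vanishing amount in $L^2$, and so it changes $\alpha^*(G_*)$ by a vanishing amount. Therefore
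$$b_{k+1}(\tau_uf_k)=K^{-X_1}\alpha(F)(1+o_R(1))+O(R^{X_1-X'})+O(R^{X_1}\eta)+o(1).$$
Finally, $|\alpha(F)|\le C$, and (3.5) bounds $|\operatorname{Cov}(F,G)|$ in (4.1) by $C(K^{-X_1}|\alpha(F)|+K^{-X'})$. We conclude by choosing $R$ large in terms of $K$, and then $\eta$ small. ∎

### 4.1 Noisy observations: proof of Lemma 4.2

Let $A_n=\Lambda_{3n}\setminus\Lambda_{2n}$, and let $(N_x)$ be independent standard Gaussians. The *observation of strength $t$ at scale $n$* is $Y=(\sqrt t\,\sigma_x+N_x)_{x\in A_n}$. Given $\sigma$, its density with respect to the law of $N$ is
$$L_Y(\sigma)=\exp\Big(\sqrt t\sum_{x\in A_n}Y_x\sigma_x-\frac t2\sum_{x\in A_n}\sigma_x^2\Big).$$
Conditioning on $Y$ thus changes only the single-site weights, and Section 2.4 applies. We write $\mathbb E_N$ for the expectation under which $Y$ is pure noise. Note that
$$\mathbb E_N\prod_iL_Y(\sigma^i)=\exp\Big(t\sum_{i<j}\sum_x\sigma^i_x\sigma^j_x\Big).\tag{4.2}$$

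**Lemma 4.3** (Screening). *For every $\eta>0$ there is $\lambda<\infty$ with the following property. For all large $n$ there is a strength $t\le\lambda/(n\varrho(n))^2$ such that*
$$\mathbb E\,|\operatorname{Cov}(f,g\mid Y)|\le\eta$$
*for all $f\in\mathcal F(\Lambda_{2n})$ and $g\in\mathcal F(\Lambda_{6n}^c)$ bounded by $1$.*

*Proof of Lemma 4.2 assuming Lemma 4.3.* Let $Y_1,Y_2$ be the observations given by Lemma 4.3 at scales $n$ and $3n$, with independent noises. Their joint density with respect to the noise is $Z=\mu[L_{Y_1}L_{Y_2}]$. Tile the two annuli by squares of side $\delta n$, and let $P$ be the $\mathbb E_N$-conditional expectation given the sums of the observations over the tiles.

We first compare $Z$ with $PZ$, by a chaos expansion as in [CSZ]. We have $Z=\sum_kI_k(h_k)/k!$, where $I_k$ is the Wiener chaos map and
$$h_k(x_1,\dots,x_k)=\mu[\sigma_{x_1}\cdots\sigma_{x_k}]\prod_i\sqrt{t(x_i)},$$
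with $t(x)$ the strength used at $x$. Thus $\mathbb E_NZ^2=\sum_k\|h_k\|_{\ell^2}^2/k!$, and $P$ replaces each $h_k$ by its averages over products of tiles. By Lemma 3.1, $\|h_k\|_{\ell^2}^2\le(C\lambda k^\gamma)^k$, and the rescaled correlations converge in $L^2$. Hence we may fix $\delta$ so that $\mathbb E_N(Z-PZ)^2\le\eta^2$ for all large $n$.

Put $u=\mathbb E[f_n\mid Y_1]$ and $v=\mathbb E[g'\mid Y_2]$, and write
$$\mathbb E[(f_n-Pu)g']=\mathbb E[(f_n-u)g']+\mathbb E[(u-Pu)(g'-v)]+\mathbb E_N[(u-Pu)\,v\,Z].$$
The first term is at most $\eta$ in absolute value, by Lemma 4.3 at scale $n$. The second is at most $2\eta$, by Lemma 4.3 at scale $3n$ after averaging over the noise of $Y_1$. The third vanishes if $Z$ is replaced by $PZ$, so it is at most $2\eta$.

Now $\mathbb E[Pu\mid\sigma]$ is a Gaussian convolution of a function bounded by $1$, evaluated at the variables $\Phi_n(\mathbf 1_Q)$ for the tiles $Q$. Its Lipschitz constant is bounded in terms of $\lambda$ and $\delta$. By the Arzelà-Ascoli theorem and tightness, along a subsequence it equals $F(\Phi_n)+o(1)$ in $L^1$ for a fixed observable $F$. This proves the first bound, with $6\eta$ in place of $\eta$. The second is proved in the same way, with the two annuli exchanged. Averaging $F$ or $G$ over a group of symmetries preserves the bounds up to $o(1)$. ∎

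### 4.2 Screening: proof of Lemma 4.3

Write $\mathbf P^Y$ for $\mathbf P^{+,-}_{\Lambda_{6n}}$ with the weights $L_Y$. Condition on the spins outside $\Lambda_{6n}$, and compare each boundary condition with $+$. By (2.3) and monotonicity,
$$|\operatorname{Cov}(f,g\mid Y)|\le4\,\mathbf P^Y[\mathcal C\cap\Lambda_{2n}\ne\emptyset].\tag{4.3}$$
We bound the right-hand side by comparing two estimates on the size of $\mathcal C$.

**Lemma 4.4.** *Let $I(t)=\mathbb E\sum_{x\in A_n}\mathbf P^Y[x\in\mathcal C]^2$, where $Y$ has strength $t$. Then $\int_0^\infty I(t)\,dt\le C$, uniformly in $n$.*

*Proof.* Let $\chi$ be a uniform sign, and sample $\sigma$ from $\mu^\chi_{\Lambda_{6n}}$. Observe the processes $t\sigma_x+B_x(t)$ for $x\in A_n$, where the $B_x$ are independent Brownian motions. Observing them up to time $t$ is equivalent to an observation of strength $t$.

By the filtering equation [El, EM], the posterior mean $m_t$ of $\chi$ is a martingale whose quadratic variation has density $\sum_x\operatorname{Cov}_t(\chi,\sigma_x)^2$. Here $\operatorname{Cov}_t$ is the posterior covariance. Since $|m_t|\le1$, the expected total quadratic variation is at most $1$. By (2.2),
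$$\operatorname{Cov}_t(\chi,\sigma_x)\ge\tfrac12(1-m_t^2)\,\mathbf P^Y[x\in\mathcal C].$$
By Lemma 2.4, the laws of $Y$ under $\mu^+_{\Lambda_{6n}}$, $\mu^-_{\Lambda_{6n}}$ and $\mu$ have bounded densities with respect to each other. In particular $1-m_t^2\ge c$, and the claim follows. ∎

**Lemma 4.5.** *There are $s,c>0$ such that the following holds whenever $n/r$ is large and $t\le s/(r\pi(r))^2$. With probability tending to $1$ as $n/r\to\infty$,*
$$\sum_{x\in A_n}\mathbf P^Y[x\in\mathcal C]\ge c\,nr\pi(r)\,\mathbf P^Y[\mathcal C\cap\Lambda_{2n}\ne\emptyset].$$

*Proof.* A *cell* is a box $b=\Lambda_r(z)$ with $z\in(2r+1)\mathbb Z^2$ and $\Lambda_{8r}(z)\subset A_n$. For $x\in b$, let $E_x$ be the event that $\omega^+$ contains a circuit around $b$ in $\Lambda_{2r}(z)$ and connects $x$ to distance $2r$ from $z$. Let $W=\sum_{x\in b}\mathbf 1_{E_x}$.

If $\mathcal C$ meets $b$ and $E_x$ occurs, then $x\in\mathcal C$. Positive association and monotonicity therefore give
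$$\sum_{x\in b}\mathbf P^Y[x\in\mathcal C]\ge w_b(Y)\,\mathbf P^Y[\mathcal C\cap b\ne\emptyset].\tag{4.4}$$
Here $w_b(Y)$ is the expectation of $W$ in $\Lambda_{4r}(z)$, with the weights $L_Y$ and the least favourable boundary conditions $(-,+)$.

Let $\mathbf E_0$ be the same expectation without the weights. By Lemma 2.4, Proposition 2.6 and (3.1), $\mathbf E_0W\ge cr^2\pi(r)$. For $x,x'\in b$ at distance $d\geq 8$, the event $E_x\cap E_{x'}$ requires two arms in disjoint boxes of radius $\lfloor d/4\rfloor$. By (2.4) and (3.1), it follows that $\mathbf E_0W^2\le Cr^4\pi(r)^2$. Call $b$ *good* if $w_b(Y)\ge\frac12\mathbf E_0W$, and *bad* otherwise.

We show that cells are good with high probability when $s$ is small. With $L_Y$ restricted to $\Lambda_{4r}(z)$,
$$\frac{w_b(Y)}{\mathbf E_0W}=\frac{\mathbf E_0[W\,L_Y(\sigma)L_Y(\sigma')]/\mathbf E_0W}{\mathbf E_0[L_Y(\sigma)]\;\mathbf E_0[L_Y(\sigma')]}.$$
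By (4.2), the first two $\mathbb E_N$-moments of the numerator, and of each factor in the denominator, are exponential moments of overlaps between at most four independent samples. In the numerator these samples are reweighted by $W/\mathbf E_0W$, which is bounded in $L^2$. By Hölder's inequality and (3.3), all these moments tend to $1$ as $s\to0$, uniformly in $r$. So under pure noise $b$ is bad with probability tending to $0$.

Now condition on the spins outside $\Lambda_{8r}(z)$. By Lemma 2.4, the density of $Y$ on $\Lambda_{4r}(z)$ is then at most $C\mu[L_Y]$, which is bounded in $L^2$ by (3.3). Hence the conditional probability that $b$ is bad is at most some $\varepsilon(s)$, where $\varepsilon(s)\to0$ as $s\to0$. By the Markov property, any $j$ given cells with non-adjacent boxes $\Lambda_{8r}(z)$ are all bad with probability at most $\varepsilon(s)^j$.

Let $M=\lfloor n/(10r)\rfloor$. The probability that some self-avoiding path of $M$ cells contains more than $M/2$ bad ones is at most $CM^28^M\varepsilon(s)^{M/200}$. We fix $s$ so that this tends to $0$ as $M\to\infty$. If $\mathcal C$ reaches $\Lambda_{2n}$, it meets every cell of some self-avoiding path of $M$ cells. Outside the exceptional event, it thus meets at least $M/2$ good cells. Summing (4.4) over the good cells proves the lemma. ∎

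*Proof of Lemma 4.3.* Let $r_j=\lfloor n/Q^j\rfloor$ and $t_j=s/(r_j\pi(r_j))^2$ for $J\le j\le2J$. By (3.1), the intervals $[t_j/2,t_j]$ are disjoint if the constant $Q$ is large enough, and $t_j\le\lambda(J)/(n\varrho(n))^2$. By Lemma 4.4, there are $j$ and $t\in[t_j/2,t_j]$ with $tI(t)\le C/J$. The Cauchy-Schwarz inequality gives
$$\mathbb E\sum_{x\in A_n}\mathbf P^Y[x\in\mathcal C]\le Cn\sqrt{I(t)}\le CJ^{-1/2}\,nr_j\pi(r_j).$$
Comparing with Lemma 4.5, we find that $\mathbb E\,\mathbf P^Y[\mathcal C\cap\Lambda_{2n}\ne\emptyset]$ is arbitrarily small when $J$ is large. We conclude by (4.3). ∎

## 5 Renormalisation around the critical measure

### 5.1 Interactions and expansions

The *blocks* of scale $k$ are the squares of side $\ell_k$ centred at the points of $\ell_k\mathbb Z^2$. A *polymer* is a finite connected set of blocks, where blocks that share a corner count as adjacent. A polymer is *small* if it has at most $16$ blocks, and *large* otherwise.

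An *interaction* of scale $k$ is a family $V=(V_P)$ indexed by polymers, where $V_P$ is an even, possibly complex, function of the spins in $P$. We require it to be covariant under $\ell_k\mathbb Z^2$ and under the symmetries of the square. Fix $a\ge2$ with $2K^2e^{-a}\le1/4$, and set
$$\|V\|=\sum_{P\ni0}e^{a(|P|-16)_+}\|V_P\|,\qquad|V|_s=\sum_{P\ni0}e^{s|P|}\|V_P\|,\qquad f_V=\sum_{P\ni0,\ P\text{ small}}\frac{V_P}{|P|}.$$
For real $V$ we have $f_V\in\mathcal E_k$ and $\|f_V\|\le\|V\|$.

We use two classical expansions. For an interaction $W$, let $\mathsf M(W)_U$ be the sum of $\prod_i(e^{W_{U_i}}-1)$ over sets of polymers $\{U_i\}$ with union $U$ and connected intersection graph. For an interaction $J$, let
$$\mathsf C(J)_U=\sum_{m\ge1}\frac1{m!}\sum_{U_1\cup\dots\cup U_m=U}\phi^T(U_1,\dots,U_m)\prod_iJ_{U_i},$$
where $\phi^T$ is the Ursell function of the intersection graph. Let $\Xi(J)$ be the sum of $\prod_iJ_{U_i}$ over sets of pairwise disjoint polymers.

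The tree-graph bound and the Kotecký-Preiss criterion ([KP], [FV, Chapter 5]) give the following. For $s\geq0$, both $\mathsf M$ and $\mathsf C$ are analytic and bounded maps from a ball around $0$ for $|\cdot|_{s+1}$ into the space with norm $|\cdot|_s$. Their derivatives at $0$ are the identity. In finite volume, for every spin configuration,
$$e^{\sum_UW_U}=\Xi(\mathsf M(W)),\qquad\Xi(J)=e^{\sum_U\mathsf C(J)_U}.\tag{5.1}$$

### 5.2 The renormalisation map

Let $V$ have scale $k$. We define an interaction $\mathcal R_kV$ of scale $k+1$ in three steps.

*Reblocking.* Let $\bar P$ be the set of blocks of scale $k+1$ that meet $P$. Define
$$W_U=\sum_{P\text{ large},\ \bar P=U}V_P+\mathbf 1_{\{U\text{ is a }3\times3\text{ square}\}}\sum_u\tau_uf_V,$$
where $u$ runs over the $K^2$ points of $\ell_k\mathbb Z^2$ in the central block of $U$. This only regroups the terms of $V$. A polymer $P$ is covered by a walk through at most $2|P|$ blocks, and any $K$ consecutive blocks of the walk meet at most four blocks of the next scale. Hence $|\bar P|\le8|P|/K+4\le|P|/2$ for large $P$, and $|W|_{a+2}\le C(K,a)\|V\|$.

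*Integration.* Let $U^\circ$ be the set of sites of $U$ whose neighbours all lie in $U$. Let $E_U$ be the conditional expectation, at parameters $q_0$, given the spins outside $U^\circ$. By the Markov property, $E_U$ maps functions of the spins in $U$ to functions of the same kind. Set $J_U=E_U\mathsf M(W)_U$ and $\tilde V=\mathsf C(J)$.

*Subtraction of constants.* For small $U$, set $(\mathcal R_kV)_U=\tilde V_U-\tilde V_U(0)$, where $0$ is the configuration $\sigma\equiv0$. For large $U$, set $(\mathcal R_kV)_U=\tilde V_U$. The constant removed per block is $e(V)=f_{\tilde V}(0)$.

The maps $\mathcal R_k$ and $e$ are analytic and bounded on a ball $\|V\|<\varepsilon_0(K,a)$, uniformly in $k$, and they preserve real interactions. The derivative $\mathcal L_k$ of $\mathcal R_k$ at $0$ sends $V$ to $(E_UW_U)$, with the constants subtracted as above. For $U$ and $u$ as in the reblocking step, we have $E_U\tau_uf_V=E_U\tau_uT_kf_V$. For large $P$, the weight of $\bar P$ in the norm is at most $e^{-a}$ times that of $P$. Therefore
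$$\|\mathcal L_kV\|\le9K^2\operatorname{osc}T_kf_V+2K^2e^{-a}\|V\|,\qquad\|\mathcal R_kV-\mathcal L_kV\|\le C(K,a)\|V\|^2.\tag{5.2}$$

For parameters $q=(\beta,\Delta)$, let $V_0(q)$ have the terms $(\Delta-\Delta_0)\sigma_x^2$ and $(\beta-\beta_c(\Delta_0))\sigma_x\sigma_y$. As long as they are defined, set $V_{k+1}(q)=\mathcal R_kV_k(q)$ and $e_{k+1}(q)=e(V_k(q))$.

**Proposition 5.1.** *There are $\varepsilon_1,C>0$, depending only on $K$ and $a$, such that the following holds. Let $q$ be real with $\max_{j\le k}\|V_j(q)\|\le\varepsilon_1$, and let $L=N\ell_k$ with $N\ge20$. Then, for both signs,*
$$\Big|\log\frac{Z^\pm_L(q)}{Z^\pm_L(q_0)}-L^2\sum_{j=1}^k\frac{e_j(q)}{\ell_j^2}\Big|\le CN^2\max_{j\le k}\|V_j(q)\|.$$

*Proof.* Let $\mu^{\mathbb T}$ be the periodic or antiperiodic measure at $q_0$. Apply the same three steps on the torus, and call the resulting interactions $V_j^{\mathbb T}$. An even function on a small polymer does not depend on the choice of lift to the plane, so the steps make sense in both cases.

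If the polymers $U_i$ are disjoint, then conditioning successively on the complements of the sets $U_i^\circ$ gives
$$\mu^{\mathbb T}\Big[\prod_i\mathsf M(W)_{U_i}\Big]=\mu^{\mathbb T}\Big[\prod_iJ_{U_i}\Big].$$
By (5.1), each step therefore preserves $\mu^{\mathbb T}[\exp\sum_PV_P]$, up to the subtracted constants.

The term indexed by $U$ is built only from $f_V$, from terms indexed by polymers inside $U$, and from conditional expectations inside $U$. By induction on $j\le k$, it follows that $V_j^{\mathbb T}$ and $V_j$ agree on every polymer contained in a square of side $16\ell_k$. In particular, the functions $f_V$ and the subtracted constants are those of the plane. Hence
$$Z^\pm_L(q)/Z^\pm_L(q_0)=\exp\Big(L^2\sum_{j\le k}e_j\ell_j^{-2}\Big)\,\mu^{\mathbb T}\Big[\exp\sum_PV^{\mathbb T}_{k,P}\Big].$$
The proof of (5.2) gives
$$\|V^{\mathbb T}_{j+1}\|\le18K^2\|V_j\|+\big(\tfrac14+C\|V_j^{\mathbb T}\|\big)\|V_j^{\mathbb T}\|.$$
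So $\|V^{\mathbb T}_k\|\le36K^2\max_{j\le k}\|V_j\|$ if $\varepsilon_1$ is small. It remains to note that $|\sum_PV^{\mathbb T}_{k,P}|\le N^2\|V_k^{\mathbb T}\|$. ∎

The constants $e_j$ cancel in the ratio $R_L$. Thus, under the hypothesis of the proposition,
$$|\log R_L(q)-\log R_L(q_0)|\le C\max_{j\le k}\|V_j(q)\|\qquad\text{for }L=20\ell_k.\tag{5.3}$$

## 6 Stability of the continuous transition

Throughout this section we assume that $X_2>2$. For $w\in\mathbb R^2$, let $v_k^w$ be the derivative of $V_k$ at $q_0$ in the direction $w$, so that $v^w_{k+1}=\mathcal L_kv^w_k$.

### 6.1 The unstable direction

**Lemma 6.1.** *For every $K$ and $a$, there is a direction $w\in\{(1,2),(2,1)\}$ such that $\limsup_k\|v_k^w\|^{1/k}\ge K^c$, where $c>0$ does not depend on $K$ or $a$. Moreover, $X_1<2$.*

*Proof.* Differentiating (5.3) at $q_0$ gives $|\partial_w\log R_{20\ell_k}|\le C\max_{j\le k}\|v^w_j\|$. The first claim follows from Lemma 2.2. If $X_1\ge2$, then Proposition 4.1(i) and (5.2) give $\|v^w_{k+1}\|\le(9C_0+1)\|v^w_k\|$ for $k\ge k_0$. This contradicts the first claim when $K$ is large. ∎

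Proposition 4.1(ii) therefore applies. For $V$ of scale $k$, write $b(V)=b_k(f_V)$. Put $C_1=9C_0$, $\theta=1/(4C_1)$ and $\Theta=K^{2-X_1}$.

**Lemma 6.2.** *Choose $K$ large and then $a$ large. Then $\Theta\ge2$, and for $k\ge k_0$ and all sufficiently small real $V$, both $V'=\mathcal R_kV$ and $V'=\mathcal L_kV$ satisfy*
$$|b(V')-\Theta b(V)|\le\theta\|V\|,\qquad\|V'\|\le C_1|b(V')|+\theta\|V\|.\tag{6.1}$$

*Proof.* Up to a constant, the contribution of $f_V$ to $f_{\mathcal L_kV}$ is $\frac19\sum E_U\tau_uf_V$. The sum has $9K^2$ terms, indexed by the nine squares $U\ni0$ and the points $u$ in their central blocks. The function $g_{k+1}$ depends only on spins outside these squares, so $b_{k+1}(E_U\tau_uf_V)=b_{k+1}(\tau_uf_V)$.

The rest of $f_{V'}$ belongs to $\mathcal E_{k+1}$ and has norm at most $2K^2e^{-a}\|V\|+C(K,a)\|V\|^2$. By Proposition 4.1(ii),
$$|b(V')-\Theta b(V)|\le\big(K^{-1}+2C_0K^2e^{-a}+C(K,a)\|V\|\big)\|V\|.$$
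The same proposition and (5.2) give
$$\|V'\|\le C_1\Theta|b(V)|+\big(C_1K^{2-X'}+2K^2e^{-a}+C(K,a)\|V\|\big)\|V\|.$$
Since $X'>2$, both brackets can be made as small as we wish. Inserting the first inequality into the second gives (6.1). ∎

We now fix $K$, $a$ and the direction $w$ of Lemma 6.1.

**Lemma 6.3.** *There is $C$ such that the following holds for all small $\varepsilon>0$. If $q$ is close enough to $q_0$, then the line $q+\mathbb Rw$ contains a point $q_*$ with $\sup_k\|V_k(q_*)\|\le C\varepsilon$.*

*Proof.* There is $k_1\ge k_0$ with $\|v^w_{k_1}\|<\frac32C_1|b(v^w_{k_1})|$. Otherwise (6.1) would give $\|v^w_{k+1}\|\le3\theta\|v^w_k\|$ for all $k\ge k_0$, contradicting Lemma 6.1.

Call a closed segment of $q+\mathbb Rw$ *admissible at scale $k$* if
$$|b(V_k)|\le\varepsilon\qquad\text{and}\qquad\|V_k\|\le2C_1\varepsilon$$
throughout the segment, and $b(V_k)$ takes the values $\varepsilon$ and $-\varepsilon$ at its ends. For $|h|\le2\varepsilon/|b(v^w_{k_1})|$ we have
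$$V_{k_1}(q+hw)=hv^w_{k_1}+O(\varepsilon^2)+O(|q-q_0|).$$
Hence, for $\varepsilon$ small and $q$ close to $q_0$, there is a segment that is admissible at scale $k_1$. On it, $\|V_j\|=O(\varepsilon)$ for $j\le k_1$.

Suppose that a segment is admissible at scale $k\ge k_1$. Then $\theta\|V_k\|\le\varepsilon/2$ on it. By (6.1), $b(V_{k+1})$ exceeds $\varepsilon$ at one end and is below $-\varepsilon$ at the other. By continuity, there is a subsegment on which $|b(V_{k+1})|\le\varepsilon$ and whose ends have the values $\pm\varepsilon$. The second inequality in (6.1) shows that this subsegment is admissible at scale $k+1$. Take $q_*$ in the intersection of these nested segments. ∎

### 6.2 Proofs of Theorems 1.2 and 1.3

**Proposition 6.4.** *If $\varepsilon$ is small enough, then (ContCrit) holds at $q_*$.*

*Proof.* By (5.3) and Lemma 2.2 at $q_0$, the ratios $R_{20\ell_k}(q_*)$ stay bounded away from $0$ and $1$. By Lemma 2.2 again, neither (SubCrit) nor (SupCrit) holds at $q_*$.

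To exclude (DiscontCrit), we show that there is no latent heat. Let $\Upsilon=K^{2-X_1/2}$, so that $K<\Upsilon<K^2$. By Proposition 4.1(i) and (5.2), for $k\ge k_0$ the map $\mathcal R_k$ is $\Upsilon$-Lipschitz on a small complex ball around $0$, provided that $K$ was chosen large. Consequently, for some $c>0$ and all $k$, the interactions $V_j(q_*+h)$ with $j\le k$ are analytic and of norm at most $\varepsilon_1$ for complex $h$ with $|h|\le2c\Upsilon^{-k}$. Cauchy's estimate gives
$$|e_j(q_*+h)+e_j(q_*-h)-2e_j(q_*)|\le C|h|^2\Upsilon^{2j}\qquad\text{for }|h|\le c\Upsilon^{-j}.$$
For small real $h$, let $k$ be the largest integer with $|h|\le c\Upsilon^{-k}$. Letting $N\to\infty$ in Proposition 5.1, we obtain
$$\Pi(q_*+h)+\Pi(q_*-h)-2\Pi(q_*)\le C|h|^2\sum_{j\le k}\Big(\frac\Upsilon K\Big)^{2j}+CK^{-2k}\le C'K^{-2k}.$$
Since $\Upsilon<K^2$, the right-hand side is $o(|h|)$. By convexity, $\Pi$ has both partial derivatives at $q_*$. Lemma 2.3 excludes (DiscontCrit), and Theorem 2.1 leaves only (ContCrit). ∎

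*Proof of Theorem 1.3.* Let $\Delta$ be close to $\Delta_0$. Since $\beta_c$ is continuous, $q=(\beta_c(\Delta),\Delta)$ is close to $q_0$. By Lemma 6.3 and Proposition 6.4, (ContCrit) holds at some point $q_*$ of the line $q+\mathbb Rw$. By Theorem 2.1, $q_*$ lies on the critical curve and the transition there is continuous.

Both coordinates of $w$ are positive and $\beta_c$ is non-increasing, so the line meets the critical curve only at $q$. Thus $q_*=q$, and the transition at $\Delta$ is continuous. Every neighbourhood of a tricritical point meets $\mathcal D$, which gives the last assertion. ∎

*Proof of Theorem 1.2.* The transition at a tricritical point is continuous, because $\mathcal D$ is open. If the correlations there converged to $S_{\rm Ising}$, the model would have a conformal limit with $X_2\ge3$, by Proposition 3.3. This contradicts Theorem 1.3. ∎

## References

[AHP] M. Aizenman, M. Harel, R. Peled. Exponential decay of correlations in the 2D random field Ising model. *J. Stat. Phys.* 180, 2020.

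[BLS] R. Bauerschmidt, M. Lohmann, G. Slade. Three-dimensional tricritical spins and polymers. *J. Math. Phys.* 61, 2020.

[Be] P. D. Beale. Finite-size scaling study of the two-dimensional Blume-Capel model. *Phys. Rev. B* 33, 1986.

[BGT] N. H. Bingham, C. M. Goldie, J. L. Teugels. *Regular Variation.* Cambridge University Press, 1987.

[BS] P. M. Bleher, Ya. G. Sinai. Investigation of the critical point in models of the type of Dyson's hierarchical models. *Comm. Math. Phys.* 33, 1973.

[Bl] M. Blume. Theory of the first-order magnetic phase change in UO₂. *Phys. Rev.* 141, 1966.

[BY] D. Brydges, H.-T. Yau. Grad φ perturbations of massless Gaussian fields. *Comm. Math. Phys.* 129, 1990.

[CGN] F. Camia, C. Garban, C. M. Newman. Planar Ising magnetization field I. Uniqueness of the critical scaling limit. *Ann. Probab.* 43, 2015.

[Ca] H. W. Capel. On the possibility of first-order phase transitions in Ising systems of triplet ions with zero-field splitting. *Physica* 32, 1966.

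[CSZ] F. Caravenna, R. Sun, N. Zygouras. Polynomial chaos and scaling limits of disordered systems. *J. Eur. Math. Soc.* 19, 2017.

[CHI] D. Chelkak, C. Hongler, K. Izyurov. Conformal invariance of spin correlations in the planar Ising model. *Ann. of Math.* 181, 2015.

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. *Ann. of Math.* 189, 2019.

[EM] A. El Alaoui, A. Montanari. An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory* 68, 2022.

[El] R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23, 2013.

[EHL] D. van Engelenburg, L. Heeney, M. Lis. Double cluster swapping for spin models: Pfaffian relations and sharpness. arXiv:2609.01362.

[FQS] D. Friedan, Z. Qiu, S. Shenker. Superconformal invariance in two dimensions and the tricritical Ising model. *Phys. Lett. B* 151, 1985.

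[FV] S. Friedli, Y. Velenik. *Statistical Mechanics of Lattice Systems.* Cambridge University Press, 2017.

[GGM] A. Giuliani, R. L. Greenblatt, V. Mastropietro. The scaling limit of the energy correlations in non-integrable Ising models. *J. Math. Phys.* 53, 2012.

[GG] B. T. Graham, G. R. Grimmett. Random-cluster representation of the Blume-Capel model. *J. Stat. Phys.* 125, 2006.

[GKP] T. S. Gunaratnam, D. Krachun, C. Panagiotis. Existence of a tricritical point for the Blume-Capel model on $\mathbb Z^d$. arXiv:2210.13394.

[KT] L. Köhler-Schindler, V. Tassion. Crossing probabilities for planar percolation. *Duke Math. J.* 172, 2023.

[KP] R. Kotecký, D. Preiss. Cluster expansion for abstract polymer models. *Comm. Math. Phys.* 103, 1986.

[OAI] OpenAI. Conformal universality of bulk Ising correlations under weak interactions. Preprint, github.com/openai/math, 2026.

[OS] K. Osterwalder, R. Schrader. Axioms for Euclidean Green's functions. *Comm. Math. Phys.* 31, 1973.

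[PM] Planted measures and planar Ising interfaces: Reconstruction, random-field limits, and quenched singularity. arXiv:2612.27205.

[Sh] S. Sheffield. Random surfaces. *Astérisque* 304, 2005.

[SW] H. Shen, H. Weber. Glauber dynamics of 2D Kac-Blume-Capel model and their stochastic PDE limits. *J. Funct. Anal.* 275, 2018.
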